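\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Hidden Roots and Sums of Small-Bias Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Taking the bitwise XOR, or sum, of independent small-bias distributions is one of the simplest ways to build a pseudorandom generator. Reingold and Vadhan asked whether such sums fool read-once branching programs. A positive answer for any constant number of summands would derandomize logarithmic space.

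We show that the answer is negative for every constant number of summands, already at width $3$. For each fixed $t$ there is a distribution on $n$ bits with bias $2^{-n^{\Omega(1)}}$ such that the sum of $t$ samples always has weight divisible by $3$ on a fixed set of $n-o(n)$ coordinates. For $t=2$ we obtain bias $2^{-\Omega(n)}$, which is optimal. Earlier counterexamples for this model had inverse polynomial bias. Our construction allows nearly $\log n/\log\log n$ summands, so an analysis that uses only the bias of the summands cannot improve on Nisan's seed length by much more than a factor $\log\log n$.

As in work of Koehler and Mossel, the root of a process on a tree can be exactly independent of every small set of observations and still be easy to compute from all of them. We build a process whose root is independent of any $K-1$ of its $K$ inputs, but is a polynomial over $\F_3$ of degree $O(\alpha(K))$, where $\alpha$ is the inverse Ackermann function. This gives $k$-wise uniform, $2^{-k}$-biased distributions whose support has rank only $(k\log n)^{O(\alpha(n))}$ over $\F_3$.
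\end{abstract}

\section{Introduction}
Whether randomness saves memory is a basic question of complexity theory. The main line of attack is to construct pseudorandom generators for read-once branching programs, which describe how a small-space algorithm uses its random bits. For programs of length $n$ and polynomial width, Nisan's generator \cite{nisan} has seed length $O(\log^2 n)$. A log-space generator with seed length $O(\log n)$ would remove the randomness at no asymptotic cost in space. See \cite{hatami-hoza} for a survey.

One candidate for such a generator is particularly simple. A distribution has small bias if it fools all parities, and such distributions can be sampled from logarithmically many bits \cite{naor-naor}. A single one fools programs of width $2$ (a result of Saks and Zuckerman, see \cite{bdvy}), but need not fool the width-$3$ program that counts modulo $3$. Sums of independent copies are much stronger: the sum of $t$ copies fools all polynomials of degree $t$ over $\F_2$ \cite{bogdanov-viola,lovett,viola}. Reingold and Vadhan asked whether the sum of two copies also fools read-once branching programs (see \cite{meka-zuckerman,lee-viola}). Any constant number of copies would serve equally well for derandomization. Several works looked for a counterexample \cite{meka-zuckerman,bdvy,lee-viola}, but either the bias was not small enough or the test was not a read-once program. Derksen, Ivanov, Lee and Viola \cite{dilv}, who refuted the related proposal of adding noise to one small-bias distribution, record that the power of sums remained unknown.

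In this work we give a counterexample for every constant number of summands (Theorem~\ref{thm:main-intro}). The test is counting modulo $3$, and the bias is $2^{-n^{\Omega(1)}}$. For two summands a separate argument lowers the bias to $2^{-\Omega(n)}$ (Theorem~\ref{thm:two-intro}).

The general construction has a parallel in reconstruction on trees. Koehler and Mossel \cite{koehler-mossel} studied broadcast processes whose channel forgets its input completely after finitely many steps. Because the forgetting is exact, any small set of leaves is exactly independent of the root, and so low-degree real polynomials have zero correlation with it. A simple recursive rule nevertheless recovers the root. We prove a similar separation with a different meaning of ``simple'': the rule should be a polynomial of very low degree \emph{modulo $3$} (Theorem~\ref{thm:root-intro}). The independence then makes a generator look uniform, while the low degree confines its outputs, and their sums, to a small subspace of $\F_3^n$ (Theorem~\ref{thm:rank-intro}).

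\subsection{Preliminaries}
\paragraph{Notation.} Logarithms are in base $2$. A \emph{trit} is an element of $\F_3$. We regard both the bits $\{0,1\}$ and the signs $\{\pm1\}$ as subsets of $\F_3$. The \emph{sum} of binary strings always means their bitwise XOR. For bits $x,y$,
\begin{equation}\label{eqn:xor}
x\oplus y=x+y+xy\qquad\text{in }\F_3 .
\end{equation}

\paragraph{Bias, rank and branching programs.}
\begin{defn}
For a random vector $X$ in $\{0,1\}^n$ and $S\subseteq[n]$, let $\bias_S(X):=|\E(-1)^{\sum_{a\in S}X_a}|$. We call $X$ \emph{$\epsilon$-biased} if $\bias_S(X)\le\epsilon$ for all $S\neq\emptyset$. We call it \emph{$k$-wise uniform} if $\bias_S(X)=0$ whenever $1\le|S|\le k$, or equivalently if any $k$ coordinates are independent uniform bits. The \emph{mod $3$ rank} $\rank_3(X)$ is the dimension of the span of the support of $X$ in $\F_3^n$.
\end{defn}

A \emph{read-once branching program} of width $W$ and length $n$ has $W$ states and a fixed initial state. At step $a$ it reads $x_a$ and updates its state by a rule that may depend on $a$. Its output $f(x)\in\{0,1\}$ is determined by the final state. We say that $X$ \emph{fools} $f$ with error $\delta$ if $\E f(X)$ is within $\delta$ of the mean of $f$ on uniform inputs. Our tests are the width-$3$ programs
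\[
\Mod_J(x):=\bone\Big(\sum_{a\in J}x_a\not\equiv0\pmod 3\Big),\qquad J\subseteq[n].
\]
The mean of $\Mod_J$ on uniform inputs is at least $\frac23(1-2^{-|J|})$.

In these terms, the problem is whether there are constants $t$ and $c$ such that the sum of $t$ independent copies of every $(nW)^{-c}$-biased distribution fools all programs of width $W$ and length $n$ with small constant error. The question of Reingold and Vadhan is the case $t=2$.

\paragraph{The inverse Ackermann function.} For integers $i\ge1$ let $A_1(i):=2i$, and let $A_{h+1}(i)$ be the result of applying $A_h$ to the number $1$ a total of $i$ times. Each $A_h$ is increasing and satisfies $A_h(i)>i$. Set
\[
\alpha(K):=\min\{h\ge1:A_h(3)\ge K\}.
\]
The first values of $A_h(3)$ are $6,8,16,65536$. For $h\ge3$ we have $A_{h+1}(3)=A_{h-1}(A_h(3))\ge2^{A_h(3)}\ge A_h(3)^2$. It follows that
\begin{equation}\label{eqn:alpha}
\alpha(K)\le K,\qquad \alpha(K)=o(K),\qquad \alpha(K^2)\le\alpha(K)+3 .
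\end{equation}

\subsection{Our Results}
\paragraph{Results for many summands.} Our main result is that a sum of small-bias distributions can miss a width-$3$ program entirely, even though the program accepts about two thirds of all strings.

\begin{theorem}[Theorem~\ref{thm:main} below]\label{thm:main-intro}
There is an absolute constant $C$ with the following property. Let $n\ge16$ and $t\ge1$ satisfy $n^{1/(Ct\alpha(t))}\ge\log n$, and let $k:=\lceil n^{1/(Ct\alpha(t))}\rceil$. Then there are a $k$-wise uniform, $2^{-k}$-biased random vector $X$ in $\{0,1\}^n$ and a set $J$ of at least $n-2\sqrt n$ coordinates such that $\Mod_J$ vanishes on every sum of at most $t$ points of the support of $X$.
\end{theorem}

The width cannot be reduced to $2$, by the result of Saks and Zuckerman. The theorem also applies to growing $t$. Sampling $t$ copies of an $\epsilon$-biased distribution in the usual way takes a seed of length $\Theta(t\log(n/\epsilon))$. We deduce in Corollary~\ref{cor:seed} that if \emph{all} such sums fool width $3$, then
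\[
t\log(n/\epsilon)=\Omega\left(\frac{\log^2n}{\alpha(n)\log\log n}\right).
\]
This is nearly the seed length that Nisan's generator needs for polynomial width.

Theorem~\ref{thm:main-intro} follows from a bound on mod $3$ rank.

\begin{theorem}[Theorem~\ref{thm:rank} below]\label{thm:rank-intro}
For all integers $2\le k\le n$ there is a $k$-wise uniform, $2^{-k}$-biased random vector $X$ in $\{0,1\}^n$ with
\[
\rank_3(X)\le(k\log n)^{O(\alpha(K))},\qquad K:=\lceil4\log n/\log k\rceil .
\]
\end{theorem}

\begin{remark}[Tightness]
For $k\ge2$, every $k$-wise uniform $X$ has $\rank_3(X)\ge\max(k,\log n)$. Indeed, its support projects onto $\{0,1\}^k$, and a basis chosen from the support forms a binary matrix with $n$ distinct columns. So only the exponent $O(\alpha(K))$ could be improved. This exponent is constant when $k=n^{\Omega(1)}$.
\end{remark}

The exact uniformity in Theorem~\ref{thm:rank-intro} comes from the following counterpart of the theorem of Koehler and Mossel.

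\begin{theorem}[Theorem~\ref{thm:root} below]\label{thm:root-intro}
For every $K\ge4$ there are an alphabet $\Sigma=\F_3^M\times\{\pm1\}$ with $M=O(K^4)$ and a function $G:\Sigma^K\to\{0,1\}$ with the following properties. On uniform inputs, $G$ is a uniform bit independent of any $K-1$ of its arguments. Also, $G$ is a polynomial over $\F_3$ of degree at most $2\alpha(K)+8$.
\end{theorem}

Thus $(-1)^G$ is orthogonal to every real function of fewer than $K$ arguments, while modulo $3$ it is a sum of functions of $O(\alpha(K))$ arguments each.

\paragraph{Results for two summands.} In the original setting of the question we determine the smallest possible bias, up to the constant in the exponent.

\begin{theorem}[Theorem~\ref{thm:two} below]\label{thm:two-intro}
There is $c>0$ such that for every sufficiently large $n$ divisible by $12$, some $2^{-cn}$-biased distribution on $\{0,1\}^n$ is supported on a set in which all Hamming distances are divisible by $3$. In particular, $\Mod_{[n]}$ vanishes on the sum of any two samples.
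\end{theorem}

No such statement holds for $c>1/4$. By Parseval's identity, the sum of two independent $\epsilon$-biased vectors is within $2^{n/2}\epsilon^2$ of uniform in total variation.

\subsection{Further Discussion}
\paragraph{Related work: limitations of sums.} The closest results are those of Meka and Zuckerman \cite{meka-zuckerman} and of Lee and Viola \cite{lee-viola}, who also improved an earlier example of Bogdanov, Dvir, Verbin and Yehudayoff \cite{bdvy}. The table lists tests that are not fooled by the sum of two copies. The earlier results also extend to more copies, with suitably adjusted bias.
\begin{center}
\begin{tabular}{lll}
Test & Bias & Reference\\ \hline
linear form modulo $3$ & constant & \cite{meka-zuckerman}\\
linear form modulo $3$ & $n^{-c}$ for some $c>0$ & \cite{lee-viola}\\
read-once program of width $n^{O(c)}$ & $n^{-c}$ for any $c$ & \cite{lee-viola}\\
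$\mathsf{NC}^2$ circuit & $2^{-\Omega(n/\log n)}$ & \cite{lee-viola}\\
polynomial-size circuit & $2^{-\Omega(n)}$ & \cite{lee-viola}\\ \hline
linear form modulo $3$ & $2^{-\Omega(n)}$ & Theorem~\ref{thm:two-intro}\\
the same, any fixed number of copies & $2^{-n^{\Omega(1)}}$ & Theorem~\ref{thm:main-intro}
\end{tabular}
\end{center}
In the third row the width grows with $1/\epsilon$, so that result is compatible with a positive answer. The route from low mod $3$ rank to a test for sums is due to \cite{meka-zuckerman} and was developed in \cite{lee-viola}. Our contribution to it is the distribution in Theorem~\ref{thm:rank-intro}. Symmetric distributions cannot be used here, since the sum of two symmetric small-bias distributions fools every test \cite{dilv}. Hoza and Lv \cite{hoza-lv} proved a seed-length barrier for sums of a different generator, that of Impagliazzo, Nisan and Wigderson.

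Our results concern what follows from small bias alone. They do not exclude that sums of some particular small-bias generator work. For width $3$, nearly optimal generators of another kind are known \cite{mrt}.

\paragraph{Comparison with reconstruction on trees.} It is shown in \cite{koehler-mossel} that exact forgetting on a tree can hide the root from all low-order statistics without making it hard to compute. Huang and Mossel \cite{huang-mossel} later proved low-degree hardness throughout the regime below the Kesten--Stigum threshold, but it is the exact form that Theorem~\ref{thm:root-intro} resembles. We cannot use the broadcast process itself, because its sibling leaves are correlated and a parity test would detect this. Our process runs from the leaves to the root and is driven by independent inputs. We therefore prove the independence statement from scratch.

\paragraph{Other ingredients.} Testing many equations by one random linear combination goes back to Razborov and Smolensky \cite{razborov,smolensky}. Encoding a computation in the distribution of cubic polynomials is the idea of randomizing polynomials \cite{ishai-kushilevitz}. Our generator follows the plan of Mossel, Shpilka and Trevisan \cite{mst}, who add one generator for small parities to another for large parities. The use of expansion and resilient predicates for small parities is standard \cite{siegel,applebaum-lovett}. For large parities we evaluate a noncommutative polynomial at random matrices, as in identity testing \cite{bogdanov-wee}. Theorem~\ref{thm:two-intro} uses the classical method of averaging over self-dual codes \cite{pless-pierce}, and does not use trees.

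\paragraph{Open Problem.} Our bias is optimal for two summands, but we do not know the truth for three or more.
\begin{question}
For each fixed $t\ge3$, is there a $2^{-\Omega(n)}$-biased distribution such that the sum of $t$ independent copies fails to fool some program of constant width?
\end{question}
It would also be interesting to remove $\alpha$ from Theorem~\ref{thm:rank-intro}. We do not expect constant degree to be possible in Theorem~\ref{thm:root-intro}. With the two primes exchanged, Khodabandeh and Shinkar \cite{ks} show that polynomials of bounded degree over $\F_2$ have acceptance probability bounded away from $1/3$.

\section{Technical Overview}
We first describe the obstacle that shapes the construction. Suppose $X$ is pairwise uniform and is generated from a fixed number of fair bits. The covariance matrix of the signs $(-1)^{X_a}$ is the identity, and all probabilities are dyadic, so we may reduce this identity modulo $3$. The result is that $\rank_3(X)\ge n-1$. On the other hand, a function of uniform trits alone is never an exactly fair bit. We will use bits and trits together.

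\paragraph{Hiding the root (Theorem~\ref{thm:root-intro}).} Consider a tree in which a vertex with $d$ children copies each child with probability $3^{1-d}$, and otherwise forgets them all and takes a uniform value in $\F_3$. Place the value $0$ at some marked leaves. The root is then exactly uniform, except on the event that it is connected by copying to a marked leaf. Each marked leaf contributes a negative power of $3$ to the probability of that event, so the shape of the tree writes this probability in base $3$. Each level of the tree adds only $1$ to the degree of the root over $\F_3$.

We want to write $1/2=0.111\ldots$, up to a shift. A tree of height $\alpha(K)+1$ can write about $K$ consecutive ones. The remaining infinite tail is half of a power of $3$. One cubic polynomial supplies it, by contributing that power of $3$ exactly when a product of $K$ signs equals $1$. If even one sign is unobserved, the total is exactly $1/2$ and the observed inputs say nothing about the output.

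\paragraph{Small bias at low rank (Theorem~\ref{thm:rank-intro}).} Each output bit applies $G$ to $K$ cells of a small random table, chosen by an expander. Any small set of outputs contains one that reads a cell no other reads, and this output is independent of the rest. Large parities need a second generator. We show that every parity of the bits $\bone(q(a)\neq0)$, for a random quadratic $q$ over $\F_3$ in $\log n$ variables, has bias at most $1-\Omega(1/\log n)$. The expander then splits a large parity into many independent pieces. All outputs are low-degree polynomials in a short seed, which bounds the rank.

\paragraph{From rank to sums (Theorem~\ref{thm:main-intro}).} By \eqref{eqn:xor}, sums of $t$ binary vectors from a space of dimension $r$ lie in a space of dimension at most $(r+1)^t$. If this is much less than $n$, the Chevalley--Warning theorem gives a large set of coordinates on which the whole space adds up to zero.

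\paragraph{Two summands (Theorem~\ref{thm:two-intro}).} When $3\mid n$, two sign vectors are orthogonal over $\F_3$ exactly when their distance is divisible by $3$. A random self-dual ternary code contains about $(2/\sqrt3)^n$ sign vectors. A computation of the $24$th moment shows that they have exponentially small bias.

\section{Organization}
Section~\ref{sec:many} constructs the tree process and proves Theorems~\ref{thm:root-intro}, \ref{thm:rank-intro} and~\ref{thm:main-intro}, in that order. Section~\ref{sec:two} proves Theorem~\ref{thm:two-intro} and can be read on its own. Neither section relies on the overview.

\section{Many Summands: Trees and Rank Modulo Three}\label{sec:many}
\subsection{A Process with Exact Forgetting}
A \emph{marked tree} is a finite rooted tree in which some leaves are marked. Its height is the largest number of edges on a path from the root to a leaf. Let $d_v$ denote the number of children of $v$. The \emph{mass} of a marked tree $T$ is
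\[
\mu(T):=\sum_{\ell\text{ marked}}\ \prod_{v\text{ proper ancestor of }\ell}3^{1-d_v}.
\]

\begin{defn}\label{def:process}
The \emph{forgetting process} on $T$ assigns a trit $Z_v$ to each vertex. A marked leaf has value $0$, and an unmarked leaf has a uniform value. An internal vertex $v$ with children $v_1,\dots,v_d$ draws uniform trits $e_1,\dots,e_{d-1}$ and $(u_{ab})_{1\le a<b\le d}$, sets $e_d:=1-e_1-\dots-e_{d-1}$, and takes the value
\[
Z_v:=\sum_{a=1}^de_aZ_{v_a}+\sum_{a<b}u_{ab}e_ae_b .
\]
All the trits drawn are independent. We write $Z_T$ for the value of the root.
\end{defn}

For $p\in[0,1]$, let $\nu_p$ be the law of a trit that is set to $0$ with probability $p$ and is uniform otherwise.

\begin{lemma}\label{lem:process}
The root $Z_T$ has law $\nu_{\mu(T)}$. If $T$ has height at most $h$, then $Z_T$ is a polynomial of degree at most $h+2$ in the trits drawn.
\end{lemma}
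\begin{proof}
Both claims hold for a single leaf. Otherwise let $T_1,\dots,T_d$ be the subtrees below the root. The vector $e$ at the root is uniform among the $3^{d-1}$ vectors whose entries add up to $1$. If $e$ is the $a$th standard basis vector, then $Z_T=Z_{T_a}$. In every other case $e$ has two nonzero entries. Then some $u_{ab}$ has a nonzero coefficient, and $Z_T$ is uniform whatever the values of the children. By induction, $Z_T$ has law $\nu_p$ with $p=3^{1-d}\sum_a\mu(T_a)=\mu(T)$. Its degree is at most $\max(3,1+\max_a\deg Z_{T_a})\le h+2$.
\end{proof}

We next show that very shallow trees can write long runs of ones in base $3$. For integers $0\le i\le j$, put
\[
s(i,j):=\sum_{c=i+1}^{j}3^{-c}=\frac{3^{-i}-3^{-j}}{2}.
\]

\begin{lemma}\label{lem:digits}
Let $h\ge1$ and $1\le i\le j\le A_h(i)$. There is a marked tree of mass $s(i,j)$ and height at most $h+1$ with exactly $j-i$ marked leaves, in which every internal vertex has a marked descendant and at most $j+1$ children.
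\end{lemma}
\begin{proof}
If $j=i$, take a single unmarked leaf. Suppose $j>i$. We give the root $i+1$ children, so it suffices that the masses of the subtrees below it add up to $s(0,j-i)$. For $c\ge1$, let $B_c$ be the tree of height one with $c+1$ leaves, exactly one of which is marked. Its mass is $3^{-c}$.

We use induction on $h$. If $h=1$, then $j-i\le i$. Take the subtrees $B_1,\dots,B_{j-i}$, and let the other children of the root be unmarked leaves.

If $h\ge2$, define $b_0:=1$ and $b_{a+1}:=\min(A_{h-1}(b_a),j-i)$. Then $b_a\le b_{a+1}\le A_{h-1}(b_a)$. Applying $A_{h-1}$ to $1$ a total of $i$ times gives $A_h(i)\ge j$, so $b_i=j-i$. Take as subtrees $B_1$ and the $i$ trees of height at most $h$ that the induction hypothesis gives for the pairs $(b_a,b_{a+1})$, $0\le a<i$. Their masses add up to $s(0,1)+s(1,j-i)=s(0,j-i)$, and they have $1+(j-i-1)$ marked leaves in total.

In both cases the root has a marked descendant and $i+1\le j+1$ children. Every other internal vertex has a marked descendant and at most $j-i+1$ children.
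\end{proof}

\subsection{Failure of Real Polynomials and Success Modulo Three}
\begin{lemma}\label{lem:coin}
For every $K\ge4$ there are $M=O(K^4)$ and a polynomial $g$ over $\F_3$ of degree at most $2\alpha(K)+8$ that maps $\F_3^M\times\{\pm1\}^K$ into $\{0,1\}$ and satisfies, for uniform $y\in\F_3^M$ and every $\sigma\in\{\pm1\}^K$,
\[
\Pr_y\big(g(y,\sigma)=1\big)=\frac12+\frac{\sigma_1\cdots\sigma_K}{2\cdot3^{K+1}} .
\]
\end{lemma}
\begin{proof}
Write $h:=\alpha(K)$ and $\chi:=\sigma_1\cdots\sigma_K$. Let $T$ be the tree given by Lemma~\ref{lem:digits} for $i=3$ and $j=K-1$. By Lemma~\ref{lem:process}, its root $Z:=Z_T$ has degree at most $h+3$ and law $\nu_p$, where
\[
p=s(3,K-1)=\frac1{54}-\frac{3^{1-K}}2 .
\]
The tree has at most $(h+1)K=O(K^2)$ internal vertices, each with at most $K$ children. Hence $Z$ uses $O(K^4)$ trits.

Take further uniform trits $u_1,\dots,u_K$ and $z_1,\dots,z_{K-1}$, put $z_0=z_K=1$, and define the cubic polynomial
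\[
Q:=\sum_{i=1}^Ku_i(z_i-\sigma_iz_{i-1}).
\]
If all the brackets vanish then $Q=0$, and otherwise $Q$ is uniform over the choice of $u$. The brackets all vanish exactly when $\chi=1$ and $z_i=\sigma_1\cdots\sigma_i$ for $1\le i<K$. So for fixed $\sigma$, the law of $Q$ is $\nu_{p'}$ with $p'=3^{1-K}(1+\chi)/2$. Note that $p+p'=\frac1{54}+\frac12 3^{1-K}\chi$.

Finally take uniform $\tau\in\F_3$ and $\eta\in\F_3^4$, and fix a set $H\subseteq\F_3^4$ of size $13$. Let $y$ be the list of all the trits drawn, and define
\[
g:=\bone(\tau=0)\,\bone(Z\neq1)+\bone(\tau=1)\,\bone(Q\neq1)+\bone(\tau=2)\,\bone(\eta\in H).
\]
This takes values in $\{0,1\}$. Over $\F_3$ we have $\bone(x\ne c)=(x-c)^2$, and every function of four trits has degree at most $8$. So $\deg g\le2+\max(2h+6,6,8)=2h+8$.

A trit with law $\nu_p$ differs from $1$ with probability $(2+p)/3$. Therefore
\[
\Pr_y(g=1)=\frac13\left(\frac{4+p+p'}{3}+\frac{13}{81}\right)
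=\frac13\cdot\frac{216+1+26}{162}+\frac{3^{1-K}\chi}{18}
=\frac12+\frac{\chi}{2\cdot3^{K+1}} .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:root}
For every $K\ge4$ there are $M=O(K^4)$ and a function $G:\Sigma^K\to\{0,1\}$, where $\Sigma=\F_3^M\times\{\pm1\}$, such that:
\begin{enumerate}
\item if any $K-1$ arguments are fixed arbitrarily and the remaining one is uniform in $\Sigma$, then the value of $G$ is a uniform bit;
\item $G$ is a polynomial over $\F_3$ of degree at most $2\alpha(K)+8$ in the $K(M+1)$ coordinates of its arguments.
\end{enumerate}
\end{theorem}
\begin{proof}
With $g$ as in Lemma~\ref{lem:coin}, define
\[
G\big((y_1,\sigma_1),\dots,(y_K,\sigma_K)\big):=g(y_1+\dots+y_K,\sigma_1,\dots,\sigma_K).
\]
A linear substitution does not increase the degree. Fix all arguments except the $i$th. Then $y_1+\dots+y_K$ is uniform and independent of $\sigma_i$. Averaging the formula of Lemma~\ref{lem:coin} over $\sigma_i$ gives $\Pr(G=1)=1/2$.
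\end{proof}

\subsection{Random Quadratics and Large Parities}
The next lemma bounds the bias of a parity of any size. The bound is weak, and we will amplify it afterwards.

\begin{lemma}\label{lem:quadratic}
Let $w\ge1$, let $S\subseteq\{0,1\}^w$ be nonempty, and let $(c_a)_{a\in S}$ be arbitrary trits. If $q$ is a uniformly random multilinear polynomial over $\F_3$ of degree at most $2$ in $w$ variables, then
\[
\left|\E(-1)^{\sum_{a\in S}\bone(q(a)+c_a\neq0)}\right|\le e^{-1/(4w)} .
\]
\end{lemma}
\begin{proof}
Write $\F_4=\{0,1,\omega,\omega^2\}$, and let $\Tr(x)=x+x^2$ be the trace to $\F_2$. For a trit $z$ we have $\bone(z\ne0)=\Tr(\omega^z)$. So the parity in question is $\Tr(Y)$, where
\[
Y:=\sum_{a\in S}\omega^{q(a)+c_a}\in\F_4 .
\]
The constant term of $q$ is uniform and independent of the other coefficients. Hence, given $Y\ne0$, the value $Y$ is uniform on $\F_4\setminus\{0\}$, and
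\[
\E(-1)^{\Tr(Y)}=1-\tfrac43\Pr(Y\ne0).
\]
We will show that $\Pr(Y\neq0)\ge2/(9w)$. The expectation then lies in $[-\frac13,1-\frac8{27w}]$, which proves the lemma.

\emph{A group with large orbits.} Let $D=3^j$ be the least power of $3$ with $D\ge w$, so that $D<3w$. Consider the $\F_4$-vector space with basis $(\delta_u)_{u\in\F_3^j}$. For $x,y\in\F_3^j$ and $z\in\F_3$, define a linear operator by
\[
P_{x,y,z}\,\delta_u:=\omega^{z+\langle y,u\rangle}\delta_{u+x}.
\]
We have $P_{x,y,z}P_{x',y',z'}=P_{x+x',\,y+y',\,z+z'+\langle y,x'\rangle}$. So these operators form a group of order $3D^2$, the Heisenberg group.

We recall the standard bound on the stabilizer of a vector $\psi\ne0$. The stabilizer contains no scalar other than $1$, so the homomorphism $P_{x,y,z}\mapsto(x,y)$ is injective on it. The commutator of two of its elements is the scalar $\omega^{\langle y,x'\rangle-\langle y',x\rangle}$, which must therefore be $1$. The image of the stabilizer is thus an isotropic subspace for a nondegenerate symplectic form on $\F_3^{2j}$, and has at most $D$ elements. Consequently, for a uniform group element $P$ and any vector $\psi'$,
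\begin{equation}\label{eqn:orbit}
\Pr(\psi'+P\psi=0)\le\frac1{3D}.
\end{equation}
This bound is trivially true also when $\psi=0$ and $\psi'\ne0$.

\emph{A nonzero vector.} Let $P_i=P_{x_i,y_i,z_i}$, $1\le i\le w$, be independent uniform group elements. Fix $a^*\in S$, and let $S_i$ be the set of $a\in S$ that agree with $a^*$ in coordinates $i+1,\dots,w$. Put
\[
\Psi_i:=\sum_{a\in S_i}\omega^{c_a}P_i^{a_i}\cdots P_1^{a_1}\delta_0 ,\qquad 0\le i\le w.
\]
Then $\Psi_0=\omega^{c_{a^*}}\delta_0\neq0$. Splitting the sum according to $a_i$ gives $\Psi_i=\psi'+P_i\psi$, where $\psi$ and $\psi'$ depend only on $P_1,\dots,P_{i-1}$ and one of them equals $\Psi_{i-1}$. By \eqref{eqn:orbit}, $\Pr(\Psi_{i-1}\ne0,\ \Psi_i=0)\le1/(3D)$. It follows that
\[
\Pr(\Psi_w\ne0)\ge1-\frac{w}{3D}\ge\frac23 .
\]

\emph{Returning to quadratics.} The multiplication rule gives $P_w^{a_w}\cdots P_1^{a_1}\delta_0=\omega^{q_0(a)}\delta_{x(a)}$, where
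\[
x(a):=\sum_ia_ix_i,\qquad q_0(a):=\sum_ia_iz_i+\sum_{i'<i}a_ia_{i'}\langle y_i,x_{i'}\rangle .
\]
For $\xi\in\F_3^j$, let $L_\xi$ be the linear functional with $L_\xi(\delta_u)=\omega^{\langle\xi,u\rangle}$. Since $D$ is odd, Fourier inversion holds over $\F_4$, and so these $D$ functionals have no common zero except $0$. Choose $\xi$ uniformly and independently, and put $q_1(a):=q_0(a)+\langle\xi,x(a)\rangle$. Then
\[
\Pr\Big(\sum_{a\in S}\omega^{q_1(a)+c_a}\neq0\Big)=\Pr\big(L_\xi(\Psi_w)\ne0\big)\ge\frac2{3D}\ge\frac2{9w}.
\]
The random polynomial $q_1$ is multilinear of degree at most $2$. Its law does not depend on $(c_a)$, and the last bound holds for every choice of $(c_a)$. Take $q_1$ independent of $q$, condition on $q$, and apply the bound with $c_a+q(a)$ in place of $c_a$. Since $q+q_1$ has the same law as $q$, we conclude that $\Pr(Y\ne0)\ge2/(9w)$.
\end{proof}

\subsection{The Generator}
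We need one standard expander.

\begin{lemma}\label{lem:expander}
Let $I$ be a set of size $n\ge2$. Let $b,K$ be positive integers with $b^{K/2}\ge n^2$, and let $m:=4b^2$. There are maps $\varphi_1,\dots,\varphi_K:I\to[m]$ such that
\begin{equation}\label{eqn:expansion}
\sum_{i=1}^K|\varphi_i(S)|>\frac{K|S|}2\qquad\text{for all }S\subseteq I\text{ with }1\le|S|\le b .
\end{equation}
\end{lemma}
\begin{proof}
Choose all values independently and uniformly. Fix $S$ of size $s\le b$, and reveal the $Ks$ values $\varphi_i(a)$, $a\in S$, one at a time. Given the past, each one repeats an earlier value of the same map with probability at most $b/m=1/(4b)$. If \eqref{eqn:expansion} fails for $S$, there are at least $Ks/2$ repeats. This has probability at most $2^{Ks}(4b)^{-Ks/2}=b^{-Ks/2}\le n^{-2s}$. A union bound gives total failure probability at most $\sum_{s=1}^bn^{-s}<1$.
\end{proof}

\begin{theorem}\label{thm:rank}
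There is an absolute constant $C_0$ with the following property. For all integers $2\le k\le n$ there is a $k$-wise uniform, $2^{-k}$-biased random vector $X$ in $\{0,1\}^n$ with $\rank_3(X)\le(k\log n)^{C_0\alpha(K)}$, where $K:=\lceil4\log n/\log k\rceil$.
\end{theorem}
\begin{proof}
Let $w:=\lceil\log n\rceil$, and index the coordinates by a set $I\subseteq\{0,1\}^w$ of size $n$. Note that $4\le K\le4w$. Put $b:=8wk$ and $m:=4b^2$. Since $b^{K/2}\ge k^{K/2}\ge n^2$, Lemma~\ref{lem:expander} gives maps $\varphi_1,\dots,\varphi_K$. Let $G:\Sigma^K\to\{0,1\}$ be as in Theorem~\ref{thm:root}.

The seed is a table with cells $(i,x)\in[K]\times[m]$. Each cell holds a uniform symbol $\theta_{i,x}\in\Sigma$ and a uniform polynomial $q_{i,x}$ as in Lemma~\ref{lem:quadratic}, all independent. Coordinate $a\in I$ reads the $K$ cells $(i,\varphi_i(a))$. Define
\[
X'_a:=G\big(\theta_{1,\varphi_1(a)},\dots,\theta_{K,\varphi_K(a)}\big),\qquad
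X''_a:=\bone\Big(\sum_{i=1}^Kq_{i,\varphi_i(a)}(a)\ne0\Big),\qquad
X_a:=X'_a\oplus X''_a .
\]
The vectors $X'$ and $X''$ are independent, so $\bias_S(X)=\bias_S(X')\bias_S(X'')$ for every $S\subseteq I$.

\emph{Small parities.} Suppose $1\le|S|\le b$. The coordinates in $S$ make $K|S|$ reads, and by \eqref{eqn:expansion} they read more than $K|S|/2$ distinct cells. So some cell is read by exactly one $a\in S$. Condition on the symbols in all the other cells. This fixes $X'_{a'}$ for every $a'\in S\setminus\{a\}$, while $X'_a$ is still a uniform bit by Theorem~\ref{thm:root}. Hence $\bias_S(X)=0$. In particular $X$ is $k$-wise uniform.

\emph{Large parities.} Suppose $|S|>b$. Applying \eqref{eqn:expansion} to a subset of size $b$, we find an $i$ with $|\varphi_i(S)|>b/2$. Condition on all $q_{i',x}$ with $i'\ne i$. For $x\in\varphi_i(S)$, the parity of $X''$ on the fiber $S\cap\varphi_i^{-1}(x)$ now depends only on $q_{i,x}$, and it has the form treated in Lemma~\ref{lem:quadratic}. These parities are conditionally independent. Multiplying the bounds and averaging over the conditioning gives
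\[
\bias_S(X)\le\bias_S(X'')\le e^{-b/(8w)}=e^{-k}\le2^{-k}.
\]

\emph{Rank.} The seed consists of the coordinates of the symbols and the coefficients of the polynomials. This is a list of
\[
N=Km\Big(M+2+w+\binom w2\Big)\le(k\log n)^{O(1)}
\]
elements of $\F_3$. Each $X'_a$ is a polynomial of degree at most $2\alpha(K)+8$ in the seed, and each $X''_a$ is the square of a linear form in the seed. By \eqref{eqn:xor}, each $X_a$ has degree at most $\Delta:=2\alpha(K)+10$. Collecting coefficients, we can write $X=\sum_ff(\text{seed})\,v_f$, where $f$ ranges over the monomials of degree at most $\Delta$ and the vectors $v_f\in\F_3^I$ are fixed. Thus $\rank_3(X)\le(N+1)^\Delta\le(k\log n)^{C_0\alpha(K)}$ for a suitable $C_0$.
\end{proof}

\begin{remark}[An explicit version]
Only Lemma~\ref{lem:expander} is nonconstructive. Instead, let $K=m$ be the least power of two exceeding $bw$, and use the maps $a\mapsto\sum_ia_i\xi^{i-1}$ for $\xi\in\F_m$. Two distinct indices collide under fewer than $w$ of these maps. The left side of \eqref{eqn:expansion} is then at least $K|S|-\binom{|S|}2w>K|S|/2$. The resulting $X$ can be sampled in polynomial time from uniform bits and trits, and has rank $(k\log n)^{O(\alpha(n))}$.
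\end{remark}

\subsubsection{A consequence: failure of sums of small-bias distributions}
We use the Chevalley--Warning theorem in the following form \cite[Chapter~6]{lidl}: polynomials over a finite field with zero constant terms have a nonzero common root, provided the number of variables exceeds the sum of their degrees. The dimension count in the next lemma is the one from \cite{meka-zuckerman,lee-viola}.

\begin{lemma}\label{lem:rank-to-sum}
Let $X$ be a random vector in $\{0,1\}^n$ with $\rank_3(X)=r$, and let $t\ge1$. There is a set $J\subseteq[n]$ with $|J|\ge n-2(r+1)^t$ such that $\Mod_J$ vanishes on every sum of at most $t$ points of the support of $X$.
\end{lemma}
\begin{proof}
Fix a basis for the span of the support. By \eqref{eqn:xor}, every sum of at most $t$ support points is an $\F_3$-linear combination of coordinatewise products of between $1$ and $t$ basis vectors, with repetitions allowed. List these products as $v_1,\dots,v_R$, where $R\le(r+1)^t$.

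Call $J\subseteq[n]$ \emph{null} if $\sum_{a\in J}v_i(a)=0$ in $\F_3$ for every $i$. The empty set is null. Let $J$ be a null set of maximum size. If $n-|J|>2R$, then the $R$ quadratic equations
\[
\sum_{a\notin J}v_i(a)z_a^2=0,\qquad1\le i\le R,
\]
have a nonzero solution $z$. Since $z_a^2=\bone(z_a\ne0)$, adding the support of $z$ to $J$ gives a larger null set, a contradiction. So $|J|\ge n-2R$, and by linearity $\Mod_J$ vanishes on all the sums in question.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge16$ and $t\ge1$, put $\lambda:=Ct\alpha(t)$ and $k:=\lceil n^{1/\lambda}\rceil$, and suppose $n^{1/\lambda}\ge\log n$. Then there are a $k$-wise uniform, $2^{-k}$-biased random vector $X$ in $\{0,1\}^n$ and a set $J\subseteq[n]$ with $|J|\ge n-2\sqrt n$ such that $\Mod_J$ vanishes on every sum of at most $t$ points of the support of $X$.
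\end{theorem}
\begin{proof}
We take $C$ to be a positive integer, chosen below. The hypotheses give $4\le k\le n$ and $k\log n\le2n^{2/\lambda}\le n^{3/\lambda}$. Let $X$ be given by Theorem~\ref{thm:rank}, and let $r$ be its rank. The parameter $K$ of that theorem satisfies $K\le4\lambda\le4Ct^2\le\max(4C,t)^4$. By \eqref{eqn:alpha},
\[
\alpha(K)\le\max\big(\alpha(4C),\alpha(t)\big)+6\le\big(\alpha(4C)+6\big)\alpha(t).
\]
Therefore
\[
(r+1)^t\le(k\log n)^{(C_0+1)\alpha(K)t}\le n^{3(C_0+1)(\alpha(4C)+6)/C}.
\]
Since $\alpha(4C)=o(C)$, we can choose $C$ so that the last exponent is at most $1/2$. Lemma~\ref{lem:rank-to-sum} now gives the set $J$.
\end{proof}

\begin{corollary}\label{cor:seed}
Let $n\ge16$, $t\ge1$ and $0<\epsilon\le1$. Suppose that the sum of $t$ independent copies of every $\epsilon$-biased distribution on $\{0,1\}^n$ fools all read-once branching programs of width $3$ with error $1/2$. Then
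\[
t\log(n/\epsilon)\ge\frac{\log^2n}{2C\alpha(n)\log\log n}.
\]
\end{corollary}
\begin{proof}
The claim is immediate if $t\ge\log n/(2C\alpha(n)\log\log n)$. Otherwise $\alpha(t)\le\alpha(n)$ and $n^{1/(Ct\alpha(t))}\ge\log^2n$. Theorem~\ref{thm:main} then gives a $2^{-\log^2n}$-biased distribution whose $t$-fold sum is never accepted by $\Mod_J$, where $|J|\ge8$. This program accepts more than half of all strings. So $\epsilon<2^{-\log^2n}$, and the claim holds in this case too.
\end{proof}

\begin{remark}[Short seeds]
Requiring the summands to have short seeds does not avoid the counterexample. Let $2^{-k}\le\epsilon\le1$, and draw $O(n/\epsilon^2)$ independent samples of $X$. By Hoeffding's inequality and a union bound over parities, the uniform distribution on these samples is $2\epsilon$-biased with positive probability. It has seed length $O(\log(n/\epsilon))$, and its support is contained in that of $X$, so the same test applies.
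\end{remark}

\section{Two Summands: Optimal Bias}\label{sec:two}
A subspace $V\subseteq\F_3^n$ is \emph{self-orthogonal} if $V\subseteq V^\perp$ for the standard inner product, and \emph{self-dual} if $V=V^\perp$. We use the following classical count.

\begin{theorem}[{\cite{pless-pierce}; see also \cite[Chapter~19]{macwilliams-sloane}}]\label{thm:mass}
Let $4\mid n$ and $0\le j<n/2$. Every self-orthogonal subspace of $\F_3^n$ of dimension $j$ is contained in exactly $2\prod_{i=1}^{n/2-j-1}(3^i+1)$ self-dual subspaces.
\end{theorem}

In this section, $x\approx y$ means that $x=(1\pm2^{-\Omega(n)})y$, and $\zeta:=e^{2\pi i/3}$. We first estimate how often $24$ sign vectors with a prescribed product are dependent, or orthogonal, over $\F_3$.

\begin{lemma}\label{lem:matrix}
Let $E:=\{x\in\{\pm1\}^{24}:x_1\cdots x_{24}=1\}$. Let $R$ be an $n\times24$ matrix over $\F_3$ whose rows are independent and uniform in $E$. Then:
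\begin{enumerate}
\item for $1\le j\le24$, $\Pr(\rank R=24-j)\le3^{-jn/2}\,2^{-\Omega(n)}$;
\item the columns of $R$ are pairwise orthogonal with probability $\approx3^{-276}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a subspace $L\subseteq\F_3^{24}$ of dimension $j$, let $\rho_L$ be the fraction of $E$ that lies in $L^\perp$. The kernel of $R$ contains $L$ with probability $\rho_L^n$. The number of subspaces $L$ is a constant, so for the first claim it suffices to show that $\rho_L<3^{-j/2}$.

The space $L^\perp$ projects injectively onto some $24-j$ coordinates, and so contains at most $2^{24-j}$ sign vectors. Hence $\rho_L\le2^{1-j}$. This suffices for $j\ge5$, because $(4/3)^5>4$. For $j\le4$, let $x$ be uniform in $\{\pm1\}^{24}$ and $v$ uniform in $L$. Using $\bone(x\in L^\perp)=\E_v\zeta^{\langle v,x\rangle}$ and $|\E\,x_i\zeta^{cx_i}|\le\sqrt3/2$ for every trit $c$, we get
\[
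\rho_L=\E\big[(1+x_1\cdots x_{24})\bone(x\in L^\perp)\big]\le2^{-j}+(\sqrt3/2)^{24}<2^{-j}+0.04 .
\]
This suffices because $3^{-j/2}-2^{-j}>0.048$ for $j=1,2,3,4$.

For the second claim, the $\binom{24}2=276$ inner products of distinct columns form a sum of $n$ independent copies of $(x_ix_{i'})_{i<i'}\in\F_3^{276}$, with $x$ uniform in $E$. The functions $x_ix_{i'}$ and the constant $1$ are distinct homomorphisms $E\to\F_3^\times$, so they are linearly independent over $\F_3$. Thus for every nonzero $c\in\F_3^{276}$, the function $\sum c_{ii'}x_ix_{i'}$ is not constant on $E$, and $|\E\,\zeta^{\sum c_{ii'}x_ix_{i'}}|<1$. All nontrivial Fourier coefficients of the $n$-fold sum are therefore $2^{-\Omega(n)}$, and Fourier inversion gives the claim.
\end{proof}

\begin{theorem}\label{thm:two}
There is $c>0$ such that for every sufficiently large $n$ divisible by $12$, there is a nonempty subset of $\{0,1\}^n$ whose uniform distribution is $2^{-cn}$-biased and in which all Hamming distances are divisible by $3$.
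\end{theorem}
\begin{proof}
We identify a bit $x$ with the sign $(-1)^x$. Let $V\subseteq\F_3^n$ be a uniformly random self-dual subspace, and let $B:=V\cap\{\pm1\}^n$. Two sign vectors at distance $d$ have inner product $n-2d\equiv d\pmod3$. So all distances in $B$ are divisible by $3$. It remains to show that $B$ is nonempty and has small bias with positive probability.

By Theorem~\ref{thm:mass}, a fixed self-orthogonal subspace of dimension $j\le24$ is contained in $V$ with probability
\[
\pi_j:=\prod_{i=n/2-j}^{n/2-1}(3^i+1)^{-1}\approx3^{-jn/2+j(j+1)/2}.
\]
Every sign vector is orthogonal to itself, since $3\mid n$. So a tuple of at most $24$ sign vectors with rank $j$ lies in $V$ with probability $\pi_j$ if its members are pairwise orthogonal, and with probability $0$ otherwise.

\emph{The size of $B$.} Put $\beta:=3(2/\sqrt3)^n$. We have $\E|B|=2^n\pi_1\approx\beta$. In $\E|B|^2$, the pairs $(x,\pm x)$ contribute $2\E|B|=2^{-\Omega(n)}\beta^2$. The number of other orthogonal pairs is $\approx4^n/3$, and each has rank $2$. They contribute $\approx4^n3^{-1}3^{-n+3}=\beta^2$. By Chebyshev's inequality, $|B|\ge\beta/2$ with probability $1-o(1)$.

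\emph{The $24$th moment.} Let $N$ be the number of tuples in $B^{24}$ whose coordinatewise product is the all-ones vector. There are $2^{23n}$ tuples of sign vectors with this product, and a uniformly random one is the list of columns of the matrix $R$ in Lemma~\ref{lem:matrix}. Thus
\[
\E N=2^{23n}\,\E\big[\bone(\text{the columns of $R$ are pairwise orthogonal})\,\pi_{\rank R}\big].
\]
We have $\pi_{24-j}=O(3^{jn/2}\pi_{24})$. By the first part of Lemma~\ref{lem:matrix}, matrices of rank less than $24$ have probability $2^{-\Omega(n)}$ and contribute at most $2^{-\Omega(n)}\pi_{24}$ to the last expectation. The second part then gives
\[
\E N\approx2^{23n}\,3^{-276}\,\pi_{24}\approx2^{23n}\,3^{-276}\,3^{-12n+300}=2^{-n}\beta^{24}.
\]

\emph{The bias.} For $S\subseteq[n]$, consider the real number $F(S):=\sum_{x\in B}\prod_{a\in S}x_a$. Expanding the power gives $\sum_SF(S)^{24}=2^nN$, and $F(\emptyset)=|B|$. By Jensen's inequality,
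\[
\E\sum_{S\ne\emptyset}F(S)^{24}\le2^n\,\E N-(\E|B|)^{24}\le2^{-c'n}\beta^{24}
\]
for some absolute $c'>0$ and all large $n$. By Markov's inequality, the sum is at most $2\cdot2^{-c'n}\beta^{24}$ with probability at least $1/2$. So there is a $V$ for which this bound and $|B|\ge\beta/2$ both hold. For this $V$ and every $S\ne\emptyset$, the bias of the uniform distribution on $B$ is $|F(S)|/|B|\le4\cdot2^{-c'n/24}$. The theorem follows with $c=c'/25$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{applebaum-lovett} B.~Applebaum and S.~Lovett. Algebraic attacks against random local functions and their countermeasures. \emph{SIAM J. Comput.}, 47(1), 2018.
\bibitem{bdvy} A.~Bogdanov, Z.~Dvir, E.~Verbin, and A.~Yehudayoff. Pseudorandomness for width-2 branching programs. \emph{Theory of Computing}, 9, 2013.
\bibitem{bogdanov-viola} A.~Bogdanov and E.~Viola. Pseudorandom bits for polynomials. \emph{SIAM J. Comput.}, 39(6), 2010.
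\bibitem{bogdanov-wee} A.~Bogdanov and H.~Wee. More on noncommutative polynomial identity testing. In \emph{CCC}, 2005.
\bibitem{dilv} H.~Derksen, P.~Ivanov, C.~H. Lee, and E.~Viola. Pseudorandomness, symmetry, smoothing: I. arXiv:2405.13143, 2024.
\bibitem{hatami-hoza} P.~Hatami and W.~M. Hoza. Paradigms for unconditional pseudorandom generators. \emph{Foundations and Trends in Theoretical Computer Science}, 16, 2024.
\bibitem{hoza-lv} W.~M. Hoza and Z.~Lv. On sums of INW pseudorandom generators. In \emph{APPROX/RANDOM}, 2025.
\bibitem{huang-mossel} H.~Huang and E.~Mossel. Optimal low degree hardness for broadcasting on trees. arXiv:2502.04861, 2025.
\bibitem{ishai-kushilevitz} Y.~Ishai and E.~Kushilevitz. Randomizing polynomials: A new representation with applications to round-efficient secure computation. In \emph{FOCS}, 2000.
\bibitem{ks} M.~M. Khodabandeh and I.~Shinkar. On sampling lower bounds for polynomials. arXiv:2605.00995, 2026.
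\bibitem{koehler-mossel} F.~Koehler and E.~Mossel. Reconstruction on trees and low-degree polynomials. arXiv:2109.06915, 2021.
\bibitem{lee-viola} C.~H. Lee and E.~Viola. Some limitations of the sum of small-bias distributions. \emph{Theory of Computing}, 13(16):1--23, 2017.
\bibitem{lidl} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.
\bibitem{lovett} S.~Lovett. Unconditional pseudorandom generators for low degree polynomials. \emph{Theory of Computing}, 5, 2009.
\bibitem{macwilliams-sloane} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.
\bibitem{mrt} R.~Meka, O.~Reingold, and A.~Tal. Pseudorandom generators for width-3 branching programs. In \emph{STOC}, 2019.
\bibitem{meka-zuckerman} R.~Meka and D.~Zuckerman. Small-bias spaces for group products. In \emph{APPROX/RANDOM}, 2009.
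\bibitem{mst} E.~Mossel, A.~Shpilka, and L.~Trevisan. On $\epsilon$-biased generators in $\mathsf{NC}^0$. \emph{Random Structures \& Algorithms}, 29(1), 2006.
\bibitem{naor-naor} J.~Naor and M.~Naor. Small-bias probability spaces: Efficient constructions and applications. \emph{SIAM J. Comput.}, 22(4), 1993.
\bibitem{nisan} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 12(4), 1992.
\bibitem{pless-pierce} V.~Pless and J.~N. Pierce. Self-dual codes over $GF(q)$ satisfy a modified Varshamov--Gilbert bound. \emph{Information and Control}, 23, 1973.
\bibitem{razborov} A.~A. Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Mathematical Notes}, 41(4), 1987.
\bibitem{siegel} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.}, 33(3), 2004.
\bibitem{smolensky} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In \emph{STOC}, 1987.
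\bibitem{viola} E.~Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Computational Complexity}, 18(2), 2009.
\end{thebibliography}

\end{document}
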